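\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Pb}{\mathbb P}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Eb}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Sc}{\mathcal S}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ER}{Erd\H{o}s--R\'enyi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Var}{Var}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A computational threshold for refuting colorability of sparse \ER\ graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
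How large must the average degree $d$ be before an efficient algorithm can prove that the random graph $\mathcal G(n,\frac dn)$ is not $q$-colorable? The vector chromatic number, a semidefinite relaxation, succeeds from $d=4(q-1)^2+O(1)$ onwards. This is four times the Kesten--Stigum threshold, and Banks and Trevisan asked whether the factor four is a real barrier.

We show, for large $q$, that it is a barrier for low-degree polynomials, and that the relaxation is nevertheless suboptimal. For $d\le 4(q-1)^2-2(q-1)$ we construct a distribution on $q$-colorable graphs that no polynomial of degree at most a small constant times $n$ strongly separates from $\mathcal G(n,\frac dn)$. For $d\ge 4(q-1)^2-\frac{q-1}{50}$ we give a polynomial-time refutation, which exploits the fact that a vertex has an integer number of neighbors in each color class. Taking low-degree hardness as the criterion, the threshold is therefore $4(q-1)^2-\Theta(q)$, and the best certifiable lower bound on the chromatic number is determined exactly for more than three quarters of all average degrees.
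\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns efficient proofs that a sparse random graph cannot be colored with few colors. We write $\Qb_{n,d}$ for the law of the \ER\ graph $\mathcal G(n,\frac dn)$, where $d$ is fixed and $n\to\infty$. The number of colors is $q$, and we put $m=q-1$ throughout.

\begin{defn}[Refutation]\label{def-refutation}
An algorithm \emph{refutes $q$-colorability at average degree $d$} if it takes a graph on $[n]$, answers either ``not $q$-colorable'' or ``unknown'', and has two properties:
\begin{itemize}
\item on a $q$-colorable input it always answers ``unknown'';
\item on a sample from $\Qb_{n,d}$ it answers ``not $q$-colorable'' with probability $1-o(1)$.
\end{itemize}
\end{defn}

The random graph stops being $q$-colorable near $d=2q\log q$ \cite{AN05,COV13}, but efficient refutations are known only at much larger degrees. The best one is due to Banks and Trevisan \cite{BT19}, who showed that the vector chromatic number succeeds for $d\ge 4m^2$. On the other side, the usual planted coloring model is believed to be indistinguishable from $\Qb_{n,d}$ below the Kesten--Stigum threshold $d=m^2$, and this is known for low-degree polynomials \cite{HS17,BBKMW21}. Banks and Trevisan asked whether $4m^2$ is a fundamental barrier, or whether more elaborate methods can reach $m^2$.

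Our main result answers this question in the low-degree framework. It also finds the sign and the order of the correction to $4m^2$.

\begin{thm}[Computational threshold for refuting colorability, informal]\label{thm-main}
The following hold for all sufficiently large $q$.
\begin{enumerate}
\item[(1)] If $d\ge 4m^2-\frac m{50}$, then a polynomial-time algorithm refutes $q$-colorability at average degree $d$.
\item[(2)] If $d\le 4m^2-2m$, then there is a constant $c>0$ such that polynomials of degree at most $cn$ cannot refute $q$-colorability at average degree $d$. Definition~\ref{def-separation} and Theorem~\ref{thm-lower} make this precise.
\end{enumerate}
\end{thm}

\begin{remark}
Suppose that $4m^2-\frac m{50}\le d\le 4m^2+6m+2$. Part (1) certifies that the chromatic number is at least $m+2$. Part (2), applied with $m+2$ colors, says that low-degree polynomials cannot certify that it is at least $m+3$. The union of these intervals over $m$ has density $6.02/8>3/4$. For every other large $d$, the two bounds differ by one.
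\end{remark}

\begin{remark}\label{rmk-sdp}
It is shown in \cite[Theorem 3 and Section 3.4]{BT19} that, for every $\varepsilon>0$, the vector chromatic number of $\mathcal G(n,\frac dn)$ is at most $\frac{d+1}{2\sqrt d}+1+\varepsilon$ with probability bounded away from zero. So this relaxation does not refute $q$-colorability when $4m^2-\frac m{50}\le d\le 4m^2-3$. On these intervals, whose union has positive density, our algorithm certifies a strictly larger chromatic number.
\end{remark}

\begin{remark}
A $q$-colorable graph has an independent set with at least $n/q$ vertices, and a cut containing at least a $\frac12+\frac1{2q}$ fraction of its edges. Apply Part (2) with $q=\frac12\sqrt d+O(1)$. It follows that low-degree polynomials cannot certify an independence ratio below $\frac{2-o_d(1)}{\sqrt d}$, or a maximum cut fraction below $\frac12+\frac{1-o_d(1)}{\sqrt d}$. These leading constants are those of the spectral certificates.
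\end{remark}

\begin{remark}
We do not determine the constant in the correction $\Theta(q)$, and our arguments need $q$ to exceed a large absolute constant. Part (1) is a statement about a polynomial-time algorithm, which we do not convert into a polynomial. Part (2) is an unconditional statement about polynomials. For general algorithms it is evidence only, since general forms of the low-degree conjecture have counterexamples \cite{BHJK25,Mao26}.
\end{remark}

\subsection{Background and related work}

\textbf{Spectral and semidefinite certificates.} Hoffman \cite{Hof70} bounded the chromatic number by the extreme adjacency eigenvalues. Coja-Oghlan \cite{CO05} showed that the Lov\'asz theta function certifies a chromatic number of order $\sqrt d$ on sparse random graphs. The sharp constant was found by Banks, Kleinberg and Moore \cite{BKM19} for random regular graphs, and by Banks and Trevisan \cite{BT19} for the vector chromatic number of \ER\ graphs. The latter work controls irregular degrees through the deformed Laplacian and the non-backtracking spectrum \cite{BLM18}, following Fan and Montanari \cite{FM17}. Our certificate starts from the same matrix. Sum-of-squares lower bounds for independent sets at constant average degree appear in \cite{KPX24}.

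\textbf{Quiet planting.} Refutation is hard whenever some distribution on colorable graphs is hard to distinguish from the random graph; see \cite{BKW20}. The closest earlier work is that of Bandeira, Banks, Kunisky, Moore and Wein \cite{BBKMW21} on random \emph{regular} graphs. They observed that an equitable planting, in which every vertex has the same number of neighbors of each other color, stays quiet up to about four times the Kesten--Stigum threshold. Their evidence comes from belief propagation, the local statistics hierarchy, and a low-degree calculation for a Gaussian analogue. The idea of balancing the colors around a vertex is theirs. Kunisky and Yu \cite{KY24} extended it to lifts of Ramanujan graphs, and Yu \cite{Yu26} studies polynomial threshold functions for detecting noisy lifts. To our knowledge, no low-degree bound beyond $d=m^2$ was known for refuting colorability of $\mathcal G(n,\frac dn)$.

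\textbf{Low-degree polynomials.} The low-degree method was developed in \cite{HS17,Hop18} and is surveyed in \cite{KWB22}. Its formulation for refutation is due to Kothari, Vempala, Wein and Xu \cite{KVWX23}, who studied colorings of $\mathcal G(n,\frac12)$. Two steps of our lower bound have precedents in the work of Chen, Ding, Gong and Li \cite{CDGL24}. One is restricting the planted law to an event of constant probability. The other is organizing a sum over leafless graphs by cycles and paths.

\subsection{Our contributions}

The proof has three main ingredients.

\medskip\noindent (i) \emph{A rounding obstruction.} A coloring that nearly attains the spectral bound must give a vertex of degree $k$ about $k/m$ neighbors of each other color. In $\mathcal G(n,\frac dn)$ the fractional part of $k/m$ is almost uniform, so most vertices miss this target by a constant amount in most colors. Both edges of the spectrum together convert these errors into a gain of order $m$ in the threshold. Integrality of neighbor counts has been used to sharpen eigenvalue bounds in other settings, for example in \cite{Kah95,GS18}.

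\medskip\noindent (ii) \emph{A planting that tolerates Poisson degrees.} The equitable model has no direct \ER\ version, because degrees are random and need not be divisible by $m$. Moreover, it is marginally stable, and near the spectral edge it amplifies degree fluctuations. We balance the colors at a vertex with a probability that depends on its degree, which damps these fluctuations at a cost of order $m$ in $d$.

\medskip\noindent (iii) \emph{A low-degree bound with dependent edges.} We condition on the degrees and work with a uniform perfect matching of half-edges. We use harmonic presentations of polynomials on matchings, which were introduced by Filmus and Lindzey \cite{FL22}. A sum-of-squares identity bounds the harmonic coefficients of a polynomial by its $L^2$ norm, with no loss growing with the degree. This allows degrees linear in $n$.

\subsection{Notation}

The degree of a vertex $v$ is $k_v$, and $\one_V$ is the indicator vector of a set $V$. The all-ones vector is $\one$. We write $\|\cdot\|$ for Euclidean and operator norms, $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm, and $\dist(y,\mathbb Z)$ for the distance from $y$ to the nearest integer. We put $\pi_k=e^{-d}d^k/k!$. ``With high probability'' refers to $n\to\infty$ with $q$ and $d$ fixed. The symbols $o_m(1)$ and $O(1/m)$ refer to $m\to\infty$, uniformly in the graph.

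\subsection{Organization of this paper}

Section~\ref{sec-framework} sets up the low-degree framework and states the two halves of Theorem~\ref{thm-main} formally. Section~\ref{sec-upper} presents the algorithm, and Section~\ref{sec-lower} proves the lower bound. The proofs of several lemmas are collected in the appendices.

\section{The low-degree polynomial framework}\label{sec-framework}

A polynomial on graphs is a real multilinear polynomial in the $\binom n2$ edge indicators. We use the definitions of \cite{KVWX23}.

\begin{defn}\label{def-separation}
Let $f=f_n$ be a sequence of polynomials, and let $\Pb_n,\Qb_n$ be laws of random graphs on $[n]$.
\begin{itemize}
\item We say that $f$ \emph{refutes $q$-colorability under $\Qb_n$} if $f(G)\ge1$ for every $q$-colorable $G$ and $\Eb_{\Qb_n}[f^2]=o(1)$.
\item We say that $f$ \emph{strongly separates} $\Pb_n$ and $\Qb_n$ if its standard deviations under both laws are $o(|\Eb_{\Pb_n}f-\Eb_{\Qb_n}f|)$.
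\end{itemize}
\end{defn}

A refuting polynomial gives a refutation in the sense of Definition~\ref{def-refutation}: answer ``not $q$-colorable'' when $f(G)<1$. We can now state our results formally.

\begin{thm}\label{thm-upper}
For all sufficiently large $q$ and all $d\ge4m^2-\frac m{50}$, there is a randomized polynomial-time algorithm that refutes $q$-colorability at average degree $d$.
\end{thm}

\begin{thm}\label{thm-lower}
For all sufficiently large $q$ there are constants $c,C>0$ with the following property. For every $0<d\le4m^2-2m$ and all large $n$, there is a probability measure $\Pb_n$ supported on $q$-colorable graphs on $[n]$ such that
\begin{equation}\label{eq-advantage}
|\Eb_{\Pb_n}f|\le C\sqrt{\Eb_{\Qb_{n,d}}[f^2]}\qquad\text{for every polynomial $f$ of degree at most $cn$.}
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Part (1) is Theorem~\ref{thm-upper}. For Part (2), a refuting polynomial would satisfy $\Eb_{\Pb_n}f\ge1$ and $\Eb_{\Qb_{n,d}}[f^2]=o(1)$, contradicting \eqref{eq-advantage}. Applying \eqref{eq-advantage} to $f-\Eb_{\Qb_{n,d}}f$ rules out strong separation as well.
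\end{proof}

It suffices to prove each theorem at the endpoint of its range. Indeed, let $d'<d$. Keeping each edge independently with probability $d'/d$ maps $\Qb_{n,d}$ to $\Qb_{n,d'}$ and preserves $q$-colorability. So a refutation at $d'$ gives one at $d$; this is the only use of randomness in our algorithm. In the other direction, averaging a polynomial over this subsampling does not increase its degree, and by Jensen's inequality it does not increase its second moment. So a measure satisfying \eqref{eq-advantage} at $d$ yields, after subsampling, one at $d'$.

\section{Refutation via rounding errors}\label{sec-upper}

This section proves Theorem~\ref{thm-upper} for $d=4m^2-\frac m{50}$. Fix a rational number $z\in(\sqrt d,\sqrt d+1/d)$. For a graph with adjacency matrix $A$, let $W$ be the diagonal matrix with entries $W_v=z+(k_v-1)/z>0$. Define
\[
L_\pm=W\pm A,\qquad h_v=W_v+k_v=(L_+\one)_v,\qquad \Sigma=\sum_vh_v,\qquad U=\{v:|k_v-d|\le d^{2/3}\}.
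\]
We also write $\overline W=z+(d-1)/z$, so that $W_v=\overline W+(k_v-d)/z$. Note that
\[
\overline W=2\sqrt d+\frac{(z-\sqrt d)^2-1}{z}<2\sqrt d .
\]

\subsection{The certificate}

Fix a finitely supported rational distribution $\nu$ within total variation distance $1/d$ of $\Poi(d)$.

\begin{defn}\label{def-certified}
A graph on $[n]$ is \emph{certified} if the following hold.
\begin{enumerate}
\item[(C1)] The matrix $L_+$ is positive semidefinite, and $L_-$ has at most one negative eigenvalue.
\item[(C2)] We have
\[
\sum_vW_v-\frac\Sigma q\le\frac n{100},\qquad \Sigma\ge dn,\qquad \sum_v(k_v-W_v)\ge\frac{dn}2,\qquad \sum_{v\notin U}h_v\le\frac nd .
\]
\item[(C3)] The empirical degree distribution is within total variation distance $2/d$ of $\nu$.
\end{enumerate}
\end{defn}

These conditions can be checked in polynomial time in exact rational arithmetic. The algorithm answers ``not $q$-colorable'' precisely when its input is certified. Theorem~\ref{thm-upper} follows from the next two statements.

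\begin{lemma}\label{lem-complete}
For large $q$, a sample from $\Qb_{n,d}$ is certified with high probability.
\end{lemma}

\begin{proposition}\label{prop-sound}
For large $q$, no certified graph is $q$-colorable.
\end{proposition}

Lemma~\ref{lem-complete} is proved in Appendix~\ref{app-complete}. We turn to the proposition.

\subsection{Soundness of the certificate}

We need a lower bound on the typical rounding error, whose proof is in Appendix~\ref{app-rounding}.

\begin{lemma}\label{lem-rounding}
Let $\mathsf k\sim\Poi(d)$. For large $m$, every $\theta\in[0.9/m,1.1/m]$ and every real $y$, we have $\Eb[\dist(\theta\mathsf k+y,\mathbb Z)^2]\ge0.083$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop-sound}]
Suppose that a certified graph has a proper coloring with classes $V_1,\dots,V_q$. Put
\[
\beta_i=\frac1\Sigma\sum_{v\in V_i}h_v,\qquad x_i=\one_{V_i}-\beta_i\one .
\]
The classes are independent sets and $\sum_i\beta_i=1$. Hence $\sum_i\langle x_i,L_+x_i\rangle=\sum_vW_v-\Sigma\sum_i\beta_i^2$, and by (C2),
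\begin{equation}\label{eq-budget}
\sum_i\langle x_i,L_+x_i\rangle+\Sigma\sum_i\Big(\beta_i-\frac1q\Big)^2=\sum_vW_v-\frac\Sigma q\le\frac n{100}.
\end{equation}
Every term on the left is nonnegative. Since $\Sigma\ge dn$, it follows that $|q\beta_i-1|\le q/(10\sqrt d)\le0.06$ for all $i$.

We claim that every color $i$ satisfies
\begin{equation}\label{eq-per-color}
\langle x_i,L_+x_i\rangle\ge\frac{0.082\,n}{(4+o_m(1))\sqrt d}.
\end{equation}
Since $q/\sqrt d\to1/2$, summing this over $i$ gives at least $(0.01025-o_m(1))n$, which contradicts \eqref{eq-budget}.

To prove the claim, fix $i$ and let $\xi=L_+x_i$. Let $g$ agree with $\xi$ on $U$ and vanish elsewhere.

\smallskip\noindent\emph{Step 1: $g$ is large.} If $v\notin V_i$, then $\xi_v$ equals the number of neighbors of $v$ in $V_i$ minus $\beta_ih_v$. Therefore
\[
\|g\|^2\ge\sum_{v\in U\setminus V_i}\dist(\beta_ih_v,\mathbb Z)^2 .
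\]
We have $h_v\ge1$ everywhere, so (C2) shows that at most $n/d$ vertices lie outside $U$. We also have $h_v\ge d/2$ on $U$ and $\Sigma\le2dn$, so $|V_i\cap U|\le4\beta_in=O(n/m)$. Finally, $\beta_ih_v$ is an affine function of $k_v$ with slope $\beta_i(1+1/z)\in[0.9/m,1.1/m]$. Lemma~\ref{lem-rounding} and (C3) now give
\begin{equation}\label{eq-g-large}
\|g\|^2\ge(0.083-O(1/m))n\ge0.082\,n .
\end{equation}

\smallskip\noindent\emph{Step 2: $g$ nearly avoids the negative direction of $L_-$.} The choice of $\beta_i$ gives $\sum_v\xi_v=\langle x_i,L_+\one\rangle=0$. Since the entries of $x_i$ lie in $[-1,1]$, we have $|\xi_v|\le h_v$. Thus $|\sum_vg_v|\le\sum_{v\notin U}h_v\le n/d$. Moreover,
\[
(L_-\one)_v=-(d-\overline W)-(1-1/z)(k_v-d).
\]
Using the definition of $U$, the Cauchy--Schwarz inequality and \eqref{eq-g-large}, we obtain
\[
|\langle g,L_-\one\rangle|\le n+d^{2/3}\sqrt n\,\|g\|\le2d^{2/3}\sqrt n\,\|g\| .
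\]
By (C2), $\langle\one,L_-\one\rangle\le-dn/2$. By (C1), $L_-$ is not negative definite on any plane, so $\langle g,L_-g\rangle\langle\one,L_-\one\rangle\le\langle g,L_-\one\rangle^2$. It follows that
\[
\langle g,L_-g\rangle\ge-8d^{1/3}\|g\|^2 .
\]

\smallskip\noindent\emph{Step 3: conclusion.} On $U$ we have $W_v\le2\sqrt d+d^{1/6}$. Hence
\[
\langle g,L_+g\rangle=2\langle g,Wg\rangle-\langle g,L_-g\rangle\le(4+o_m(1))\sqrt d\,\|g\|^2 .
\]
The Cauchy--Schwarz inequality for the positive semidefinite form $L_+$ yields
\[
\|g\|^4=\langle g,L_+x_i\rangle^2\le\langle g,L_+g\rangle\,\langle x_i,L_+x_i\rangle .
\]
Together with \eqref{eq-g-large}, this proves \eqref{eq-per-color}.
\end{proof}

\section{Low-degree hardness for the refutation problem}\label{sec-lower}

This section proves Theorem~\ref{thm-lower} for the integer $d=4m^2-2m$. We fix a large $q$ and put $\kappa=q(q-1)$. All constants in this section may depend on $q$.

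\subsection{Reduction to perfect matchings}

Let $\lambda=-n\log(1-d/n)$. Form a multigraph on $[n]$ with $\Poi(\lambda n/2)$ edges, whose endpoints are independent and uniform. Deleting loops and merging parallel edges produces a sample from $\Qb_{n,d}$.

Given its degree sequence, this multigraph is a configuration model. That is, each vertex $v$ carries $k_v$ half-edges, and the $N=\sum_vk_v$ half-edges are paired by a uniform perfect matching $\mathsf M$. We denote the uniform law of $\mathsf M$ by $\mathsf U$.

Let $n_k$ be the number of vertices of degree $k$. Call a degree sequence \emph{good} if
\begin{enumerate}
\item[(D1)] $\kappa$ divides $N$;
\item[(D2)] $\sum_v2^{\kappa k_v}\le C_1n$;
\item[(D3)] $|N/n-d|\le\delta_n$ and $\sup_k|n_k/n-\pi_k|\le\delta_n$.
\end{enumerate}
Since $N/2$ is Poisson with diverging mean, (D1) has probability tending to $2/\kappa$. The exponential moments of $k_v$ are bounded in $n$, so by Markov's inequality we can choose $C_1\ge 3$ such that (D2) fails with probability at most $1/(2\kappa)$. By the law of large numbers, (D3) holds with high probability if $\delta_n\to0$ slowly enough. Thus, for large $n$, the degree sequence is good with probability at least $1/\kappa$.

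Let $\Sc_j$ be the set of partial matchings of the half-edges with $j$ edges. For $S\in\Sc_j$, write $V(S)$ for its set of $2j$ half-edges, and let $X_S$ be the indicator that $S\subset\mathsf M$. A function of $\mathsf M$ has \emph{degree at most $D$} if it is a linear combination of the $X_S$ with $|S|\le D$.

\begin{proposition}\label{prop-matching}
There are constants $c_0,C_0>0$ such that the following holds for all large $n$ and every good degree sequence. There is a law $\mathsf P$ on perfect matchings, under which the multigraph is always $q$-colorable, such that $(\Eb_{\mathsf P}f)^2\le C_0\,\Eb_{\mathsf U}[f^2]$ for every $f$ of degree at most $c_0N$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm-lower}]
To define $\Pb_n$, sample the degree sequence conditioned on being good, sample $\mathsf M$ from $\mathsf P$, and merge parallel edges.

Fix a good degree sequence. A monomial in at most $cn$ edge indicators of the simple graph is determined by the partners of the half-edges at $cn$ or fewer vertices. By (D2) and Jensen's inequality, any $j$ vertices carry at most $j\log_2(C_1n/j)$ half-edges. This is at most $c_0N$ for all $j\le cn$, provided that $c$ is small. So a polynomial $f$ of degree at most $cn$ on graphs has degree at most $c_0N$ as a function of $\mathsf M$.

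Apply Proposition~\ref{prop-matching} and average over good degree sequences. By Jensen's inequality, $(\Eb_{\Pb_n}f)^2\le\kappa C_0\,\Eb_{\Qb_{n,d}}[f^2]$.
\end{proof}

\subsection{The planted model}

Let $\Tc=\{(\sigma,\tau)\in[q]^2:\sigma\ne\tau\}$, a set of size $\kappa$. Each half-edge $a$ will receive a \emph{type} $t_a=(\sigma,\tau)\in\Tc$. Here $\sigma$ is the color of its vertex, and $\tau$ is the color it requests at the other end. The reversal of $s=(\sigma,\tau)$ is $\bar s=(\tau,\sigma)$.

Let $\Hc$ be the space of mean-zero functions on $\Tc$, with the $L^2$ inner product of the uniform measure. On $\Hc$, let $J$ be the reversal operator $JF(s)=F(\bar s)$, and let $\Pi$ be conditional expectation given the first coordinate.

\paragraph{The rule at one vertex.} We define a law $\mu_k$ on $\Tc^k$ for a vertex of degree $k$. First choose its color $\sigma$ uniformly. Then choose the $k$ requests among the other $m$ colors in one of two ways.
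\begin{itemize}
\item \emph{Free:} the requests are independent and uniform.
\item \emph{Balanced:} write $k=jm+r$ with $0\le r<m$. A uniform set of $r$ colors is requested $j+1$ times each and the other colors $j$ times each, in uniformly random order.
\end{itemize}
For $k=1$ the two ways coincide. For $k\ge2$, two given balanced requests agree with probability
\[
\frac{k^2/m+r(m-r)/m-k}{k(k-1)}=\frac{1-(m-1)\eta_k^*}{m},\qquad\text{where}\quad\eta_k^*=\frac{k-\frac{r(m-r)}{m-1}}{k(k-1)} .
\]
Define
\begin{equation}\label{eq-eta}
\eta_k=\frac1{\max\{k,d\}+m/2}.
\end{equation}
We have $\eta_k\le\eta_k^*$. Indeed, $\eta_k^*=1/(m-1)$ for $2\le k<m$, while for $k\ge m\ge4$ we have $\eta_k^*\ge(k-m/3)/k^2\ge1/(k+m/2)$.

Under $\mu_k$, the requests are balanced with probability $\eta_k/\eta_k^*$ and free otherwise. All probabilities under $\mu_k$ are rational, and each coordinate is uniform on $\Tc$. By the symmetry between colors, two distinct half-edges $a,b$ of the vertex satisfy
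\[
\Eb[F(t_b)\mid t_a]=K_kF(t_a)\quad\text{for }F\in\Hc,\qquad\text{where}\quad K_k=\Pi-\eta_k(I-\Pi).
\]

The next lemma says that this rule lies below its own Kesten--Stigum threshold. It is the only place where we use the exact value of $d$, and it is proved in Appendix~\ref{app-stable}.

\begin{lemma}\label{lem-stable}
Let $\mathsf k\sim\Poi(d)$, and define a linear map on operators $Y$ on $\Hc$ by
\[
\Psi(Y)=d\,\Eb\big[JK_{\mathsf k+2}\,Y\,K_{\mathsf k+2}J\big].
\]
If $q$ is large enough, then $\Psi^\ell\to0$ as $\ell\to\infty$.
\end{lemma}

\paragraph{Blocks.} We need every type to occur exactly $R=N/\kappa$ times, and we also want independence. To get both, we partition the non-isolated vertices into blocks. Types are assigned independently across blocks, and all types occur equally often within each block.

Let $\Delta$ be a large constant. Let $\Lambda$ be a large constant such that $\Lambda\mu_k$ is integer-valued for all $1\le k\le\Delta$; in particular $\kappa$ divides $\Lambda$. There are two kinds of blocks.
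\begin{itemize}
\item A \emph{full block} consists of $\Lambda$ vertices of a common degree $k\le\Delta$. They receive, in uniformly random order, a list containing each $\mathbf t\in\Tc^k$ exactly $\Lambda\mu_k(\mathbf t)$ times.
\item A \emph{special block} consists of one vertex of degree $k\ge1$ and $(\kappa-1)k$ further vertices of degree one. All half-edges of the first vertex receive the same uniformly random type. The further vertices receive $k$ copies of every other type, in uniformly random order.
\end{itemize}

We fix the partition deterministically. For each $2\le k\le\Delta$, form as many full blocks as possible. Put each leftover vertex of such a degree, and each vertex of degree above $\Delta$, into a special block of its own. This uses at most $\kappa\sum_{v:k_v>\Delta}k_v+O(1)$ vertices of degree one. By (D2) and (D3), that many are available when $\Delta$ is large. By (D1), the number of remaining vertices of degree one is a multiple of $\kappa$. Split them into full blocks and $O(1)$ special blocks with $k=1$.

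\begin{defn}[The planted matching]
Assign types independently across blocks as above. Then, independently for each pair of colors $\sigma<\tau$, match the $R$ half-edges of type $(\sigma,\tau)$ to the $R$ half-edges of type $(\tau,\sigma)$ by a uniform bijection. We write $\mathsf P$ for the law of the resulting matching.
\end{defn}

Every edge joins vertices of different colors, so the multigraph is $q$-colorable. Each $t_a$ is uniform on $\Tc$.

A \emph{link} is an ordered pair $(a,b)$ of distinct half-edges in the same block. For a link, define $K_{ab}F(s)=\Eb[F(t_b)\mid t_a=s]$, which is a contraction on $\Hc$. The next lemma, proved in Appendix~\ref{app-blocks}, shows that blocks preserve the conclusion of Lemma~\ref{lem-stable}.

\begin{lemma}\label{lem-blocks}
One can choose $\Delta$, $\Lambda$ and constants $\delta\in(0,1)$ and $C_2$ such that the following holds for all large $n$ and every good degree sequence. For every self-adjoint operator $\phi$ on $\Hc$ with $\|\phi-J\|\le\delta$,
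\[
\sum_{\ell\ge0}N^{-\ell}\sum_{\text{\rm links }(a_1,b_1),\dots,(a_\ell,b_\ell)}\big\|\phi K_{a_1b_1}\cdots\phi K_{a_\ell b_\ell}\big\|_{\HS}^2\le C_2 .
\]
\end{lemma}

\subsection{Reduction to harmonic coefficients}

The functions $X_S$ are linearly dependent, because every half-edge has exactly one partner. We remove this redundancy as in \cite{FL22}. An array $\mathbf c=(c_S)_{S\in\Sc_j}$ is \emph{harmonic} if
\[
\sum_{b\notin V(S')\cup\{a\}}c_{S'\cup\{ab\}}=0\qquad\text{for all }S'\in\Sc_{j-1}\text{ and }a\notin V(S').
\]
For $j=0$ there is no condition. Write $f_{\mathbf c}=\sum_Sc_SX_S$. The following lemma is proved in Appendix~\ref{app-harmonic}.

\begin{lemma}\label{lem-harmonic}
Let $D\le N/4$. Every $f$ of degree at most $D$ can be written as $\sum_{j\le D}f_{\mathbf c^{(j)}}$ with harmonic arrays $\mathbf c^{(j)}\in\mathbb R^{\Sc_j}$, and then
\[
\sum_{j\le D}N^{-j}\|\mathbf c^{(j)}\|^2\le\Eb_{\mathsf U}[f^2].
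\]
\end{lemma}

We next compute the planted moments. Let $S\in\Sc_j$ with $j\le R$, and condition on the types. If $t_b=\bar t_a$ for every edge $ab\in S$, then $S\subset\mathsf M$ with probability $\prod_{\sigma<\tau}(R-j_{\sigma\tau})!/R!$. Here $j_{\sigma\tau}$ counts the edges of $S$ with colors $\{\sigma,\tau\}$. Otherwise the probability is zero.

To factorize this expression, let $(\Gamma_{\sigma\tau})_{\sigma<\tau}$ be independent Gamma variables with shape $R+1$ and unit scale, independent of the types. They satisfy $\Eb[\Gamma_{\sigma\tau}^{-i}]=(R-i)!/R!$ for $0\le i\le R$. Define $g$ on $\Tc$ by $g(\sigma,\tau)=g(\tau,\sigma)=R/\Gamma_{\sigma\tau}$. Then
\begin{equation}\label{eq-moments}
\Eb_{\mathsf P}X_S=N^{-j}\,\Eb_g\Eb_t\prod_{ab\in S}\psi_g(t_a,t_b),\qquad\text{where}\quad\psi_g(s,s')=\kappa\,g(s)\,\one_{\{s'=\bar s\}} .
\end{equation}

Write the symmetric kernel $\psi_g$ as $\phi_g(s,s')+\chi_g(s)+\chi_g(s')$, where $\phi_g$ has mean zero in each variable. As an integral operator on $\Hc$, the kernel $\phi_g$ is the compression of $F\mapsto g\cdot JF$ to $\Hc$. It is self-adjoint, and
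\begin{equation}\label{eq-phi}
\|\phi_g-J\|\le\max_s|g(s)-1|,\qquad\max_{s,s'}|\phi_g(s,s')|\le4\kappa\max_sg(s).
\end{equation}

The terms $\chi_g$ vanish when paired with a harmonic array $\mathbf c$. To see this, fix $g$ and the types. For a real parameter $u$, put $w_{ab}(u)=\phi_g(t_a,t_b)+u\chi_g(t_a)+u\chi_g(t_b)$. Then
\[
\frac{\mathrm d}{\mathrm du}\sum_{S\in\Sc_j}c_S\prod_{e\in S}w_e(u)=\sum_{S'\in\Sc_{j-1}}\Big(\prod_{e\in S'}w_e(u)\Big)\sum_{a\notin V(S')}\chi_g(t_a)\sum_{b}c_{S'\cup\{ab\}}=0 .
\]
Thus we may replace $\psi_g$ by $\phi_g$ when we use \eqref{eq-moments} to evaluate $\Eb_{\mathsf P}f_{\mathbf c}$. Set
\[
\Phi_g(S)=\Eb_t\prod_{ab\in S}\phi_g(t_a,t_b),\qquad Z_D(g)=\sum_{|S|\le D}N^{-|S|}\Phi_g(S)^2 .
\]
Lemma~\ref{lem-harmonic}, together with the Cauchy--Schwarz and Jensen inequalities, gives for $D\le R$ that
\begin{equation}\label{eq-duality}
(\Eb_{\mathsf P}f)^2\le\Eb_{\mathsf U}[f^2]\cdot\Eb_g[Z_D(g)]\qquad\text{whenever }\deg f\le D .
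\end{equation}

\subsection{Bounds on the planted moments}

We now bound $Z_D(g)$ for $D=\lfloor c_0N\rfloor$. Let $\mathcal E$ be the event that $\max_s|g(s)-1|\le\delta$.

\begin{lemma}\label{lem-graph-sum}
If $c_0$ is small enough, then $Z_D(g)\le2e^{\kappa C_2}$ on $\mathcal E$.
\end{lemma}

\begin{proof}
Write $\phi=\phi_g$. By \eqref{eq-phi}, Lemma~\ref{lem-blocks} applies to $\phi$, and $\|\phi\|\le2$.

Suppose that some block contains exactly one half-edge of $S$. The type of that half-edge is uniform, and independent of the types of all other half-edges of $S$. Since $\phi$ is centered, $\Phi_g(S)=0$. We therefore consider only those $S$ for which no such block exists.

Call a block a \emph{junction} if it contains at least three half-edges of $S$. By following edges through the blocks that contain exactly two, we split $S$ uniquely into cycles and chains.
\begin{itemize}
\item A \emph{cycle} has $\ell\ge1$ links $(a_1,b_1),\dots,(a_\ell,b_\ell)$ and the $\ell$ edges $b_1a_2,\dots,b_\ell a_1$. It contributes the factor $\tr(\phi K_{a_1b_1}\cdots\phi K_{a_\ell b_\ell})$ to $\Phi_g(S)$. The square of this factor is at most $\kappa\|\phi K_{a_1b_1}\cdots\phi K_{a_\ell b_\ell}\|_{\HS}^2$.
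\item A \emph{chain} joins two half-edges $u,u'$ in junctions through $\ell\ge0$ links, and has the $\ell+1$ edges $ua_1,b_1a_2,\dots,b_\ell u'$. Averaging over its interior blocks leaves the kernel of $\phi K_{a_1b_1}\cdots\phi K_{a_\ell b_\ell}\phi$, evaluated at $(t_u,t_{u'})$. A kernel on $\Tc^2$ is pointwise at most $\kappa$ times its Hilbert--Schmidt norm. So the square of this factor is at most $4\kappa^2\|\phi K_{a_1b_1}\cdots\phi K_{a_\ell b_\ell}\|_{\HS}^2$, whatever the types in the junctions.
\end{itemize}

The \emph{skeleton} of $S$ is the set of its half-edges that lie in junctions, together with their pairing by chains. We sum the above bounds with the weight $N^{-|S|}$, dropping the requirement that different cycles and chains be disjoint. By Lemma~\ref{lem-blocks}, all sets of cycles together contribute a factor at most $e^{\kappa C_2}$. The chains between two given half-edges contribute at most $4\kappa^2C_2/N$. Hence
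\begin{equation}\label{eq-skeleton}
Z_D(g)\le e^{\kappa C_2}\sum_{r=0}^D\mathrm{Sk}_r\Big(\frac{4\kappa^2C_2}N\Big)^r,
\end{equation}
where $\mathrm{Sk}_r$ is the number of skeletons with $r$ pairs.

Let $|B|$ be the number of half-edges in a block $B$. By (D2), $\sum_B2^{|B|}\le C_3n$ with $C_3=2^{\Lambda\Delta}+C_1$. A skeleton meets each block in no half-edges or in at least three. So for $r\ge1$ and $0<x\le1$,
\[
\mathrm{Sk}_r\le(2r)^rx^{-2r}\prod_B\big(1+2^{|B|}x^3\big)\le(2r)^rx^{-2r}e^{C_3nx^3}.
\]
Take $x=(r/n)^{1/3}$. The $r$-th term of the sum in \eqref{eq-skeleton} is then at most $(C_4(r/n)^{1/3})^r$ for a constant $C_4$. If $c_0$ is small, this is at most $2^{-r}$ for all $1\le r\le D$. The term with $r=0$ equals one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-matching}]
By \eqref{eq-duality} and Lemma~\ref{lem-graph-sum}, it remains to bound $\Eb_g[Z_D(g)\one_{\mathcal E^c}]$. Chernoff's bound gives $\Pr(\mathcal E^c)\le e^{-c_1N}$ for some constant $c_1>0$ and all large $n$.

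Take $c_0\le1/(8\kappa)$, so that $4D\le R/2$. For $j\le D$ we then have
\[
\Eb\big[\max_sg(s)^{4j}\big]\le\kappa R^{4j}\frac{(R-4j)!}{R!}\le\kappa2^{4j}.
\]
We also have $|\Sc_j|\le N^{2j}/j!$. By \eqref{eq-phi} and the Cauchy--Schwarz inequality,
\[
\Eb_g[Z_D(g)\one_{\mathcal E^c}]\le\sqrt\kappa\,e^{-c_1N/2}\sum_{j\le D}\frac{(64\kappa^2N)^j}{j!}\le\sqrt\kappa\,e^{-c_1N/2}\Big(\frac{64e\kappa^2}{c_0}\Big)^{c_0N}.
\]
This tends to zero if $c_0$ is small. The proposition follows with $C_0=2e^{\kappa C_2}+1$.
\end{proof}

\appendix

\section{Supplementary proofs for Section~\ref{sec-upper}}

\subsection{Proof of Lemma~\ref{lem-complete}}\label{app-complete}

We use two published results about the non-backtracking matrix $\mathsf B$ of a graph with edge set $E$.
\begin{itemize}
\item The Ihara--Bass identity \cite{Bass92} states that
\[
\det(sI-\mathsf B)=(s^2-1)^{|E|-n}\det H(s),\qquad H(s)=(s^2-1)I-sA+\operatorname{diag}(k_v).
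\]
\item Bordenave, Lelarge and Massouli\'e \cite[Theorem 3]{BLM18} proved the following for fixed $d>1$. With high probability under $\Qb_{n,d}$, one eigenvalue of $\mathsf B$ equals $d+o(1)$, and all the others, counted with algebraic multiplicity, have modulus at most $\sqrt d+o(1)$.
\end{itemize}

Consequently, with high probability $\det H(s)$ has no zero in $(-\infty,-z]$, and has a single simple zero in $[z,\infty)$. The matrix $H(s)$ is positive definite when $|s|$ is large. By continuity, $zL_+=H(-z)$ is positive definite, as in \cite{FM17,BT19}.

Suppose that $zL_-=H(z)$ had two negative eigenvalues. Then each of the two smallest eigenvalues of $H(s)$ would vanish at some $s>z$. This would give either two zeros of $\det H$, or one point where $H$ has nullity at least two and hence $\det H$ has a multiple zero. Both are excluded, so (C1) holds.

The empirical degree distribution and its mean converge in probability to $\Poi(d)$ and $d$. This gives (C3). It also shows that $\frac1n(\sum_vW_v-\Sigma/q)$ converges to
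\[
\frac{m\overline W-d}q\le\frac{2m\sqrt d-d}q\le\frac{4m^2-d}{2q}=\frac m{100q}<\frac1{100}.
\]
Likewise, $\Sigma/n\to d+\overline W>d$ and $\frac1n\sum_v(k_v-W_v)\to d-\overline W>d/2$. Finally, by the Poisson tail bound, the limit of $\frac1n\sum_{v\notin U}h_v$ is $e^{-\Omega(d^{1/3})}$, which is less than $1/d$ for large $m$. This proves (C2). \qed

\subsection{Proof of Lemma~\ref{lem-rounding}}\label{app-rounding}

We use the Fourier series
\[
\dist(x,\mathbb Z)^2=\frac1{12}+\sum_{j\ge1}\frac{(-1)^j\cos(2\pi jx)}{\pi^2j^2}.
\]
For $1\le j\le m/3$ we have $j\theta\le1/2$, and hence $1-\cos(2\pi j\theta)\ge8j^2\theta^2$. Since $d\theta^2\ge3$,
\[
\big|\Eb e^{2\pi\mathrm ij\theta\mathsf k}\big|=e^{-d(1-\cos(2\pi j\theta))}\le e^{-24}.
\]
The terms with $j>m/3$ contribute $O(1/m)$. So the expectation in the lemma is at least $\frac1{12}-e^{-24}-O(1/m)$, which exceeds $0.083$ for large $m$. \qed

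\section{Supplementary proofs for Section~\ref{sec-lower}}

\subsection{Proof of Lemma~\ref{lem-stable}}\label{app-stable}

Let $\eta^{(1)},\eta^{(2)},\dots$ be independent copies of $\eta_{\mathsf k+2}$, and let $T_j=J(\Pi-\eta^{(j)}(I-\Pi))$. Then $\|\Psi^\ell(Y)\|\le\|Y\|\,d^\ell\,\Eb\|T_1\cdots T_\ell\|^2$. It suffices to show that $d^\ell\,\Eb\|T_1\cdots T_\ell\|^2\to0$.

\smallskip\noindent\emph{Reduction to a scalar recursion.} For a nonzero mean-zero function $u$ on $[q]$, put $F_u(\sigma,\tau)=u(\sigma)$ and $G_u(\sigma,\tau)=u(\tau)$. The operator $J$ exchanges $F_u$ and $G_u$, while $\Pi F_u=F_u$ and $\Pi G_u=-F_u/m$.

The orthogonal complement of all these functions in $\Hc$ is invariant under $J$, and $\Pi$ vanishes on it. There $\|T_j\|=\eta^{(j)}\le1/d$, so this subspace contributes at most $d^{-\ell}$.

On the plane with basis $(F_u,G_u)$, the operator $T_j$ has matrix
\[
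\begin{pmatrix}0&-\eta^{(j)}\\1&-(1+\eta^{(j)})/m\end{pmatrix}.
\]
Its transpose maps $(y_{j-1},y_j)$ to $(y_j,y_{j+1})$, where $y_{j+1}=-\frac{1+\eta^{(j)}}my_j-\eta^{(j)}y_{j-1}$. Put $b_j=(-\sqrt d)^jy_j$ and $\gamma=\sqrt d/m$. The recursion becomes
\[
b_{j+1}=\gamma(1+\eta^{(j)})b_j-d\eta^{(j)}b_{j-1}.
\]
It remains to prove that $\sum_j\Eb b_j^2<\infty$ for all deterministic $b_0,b_1$.

\smallskip\noindent\emph{A criterion.} Let $\bar\eta=\Eb\eta^{(1)}$, and set
\[
\alpha=\gamma(1+\bar\eta),\qquad\beta=d\bar\eta,\qquad\varsigma^2=\Var(d\eta^{(1)}).
\]
Then
\[
b_{j+1}=\alpha b_j-\beta b_{j-1}+\zeta_j,\qquad\zeta_j=d(\eta^{(j)}-\bar\eta)\Big(\frac\gamma db_j-b_{j-1}\Big).
\]
The $\zeta_j$ are martingale differences, and $\Eb\zeta_j^2=\varsigma^2\,\Eb(\frac\gamma db_j-b_{j-1})^2$.

Suppose that $0<\beta<1$ and $|\alpha|<1+\beta$. Then all solutions of the recursion without $\zeta_j$ decay geometrically. The solution $(\omega_j)$ with $\omega_{-1}=0$ and $\omega_0=1$ satisfies the standard variance formula for a second-order autoregression:
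\[
\Theta:=\sum_{j\ge0}\omega_j^2=\frac{1+\beta}{(1-\beta)(1+\beta-\alpha)(1+\beta+\alpha)}.
\]
Now $b_j$ is a deterministic solution plus $\sum_{1\le i<j}\omega_{j-1-i}\zeta_i$. By orthogonality and the triangle inequality in $L^2$, for every $L$,
\[
\sum_{j\le L}\Eb b_j^2\le C+\Theta\varsigma^2(1+\gamma/d)^2\sum_{j\le L}\Eb b_j^2,
\]
where $C$ does not depend on $L$. It therefore suffices to check the two conditions on $\alpha,\beta$, and that $\Theta\varsigma^2(1+\gamma/d)^2<1$.

\smallskip\noindent\emph{Verification.} Let $\varepsilon=d^{-1/2}$. By \eqref{eq-eta},
\[
\frac{1-d\eta^{(1)}}\varepsilon=\sqrt d\;\frac{(\mathsf k+2-d)_++m/2}{\max\{\mathsf k+2,d\}+m/2}.
\]
As $m\to\infty$, this converges in distribution to $\mathsf Z_++\frac14$, where $\mathsf Z$ is a standard Gaussian. Its fourth moments are bounded, so its mean and variance converge to
\[
\mathsf a=\frac14+\frac1{\sqrt{2\pi}}=0.6489\ldots,\qquad\mathsf v=\frac12-\frac1{2\pi}=0.3408\ldots.
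\]
Also $\gamma=\sqrt{4-2/m}=2-\varepsilon+O(\varepsilon^2)$ and $\bar\eta\le\varepsilon^2$. Therefore
\[
1-\beta=(\mathsf a+o_m(1))\varepsilon,\qquad1+\beta-\alpha=(1-\mathsf a+o_m(1))\varepsilon,\qquad\varsigma^2=(\mathsf v+o_m(1))\varepsilon^2 .
\]
The conditions on $\alpha$ and $\beta$ thus hold for large $m$, and
\[
\Theta\varsigma^2(1+\gamma/d)^2\longrightarrow\frac{\mathsf v}{2\mathsf a(1-\mathsf a)}<0.75 .
\]
This completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem-blocks}}\label{app-blocks}

By Lemma~\ref{lem-stable}, $\|\Psi^L\|\le1/3$ for some $L$. Hence there are constants $\delta_1>0$ and $C_2$ with the following property. Every linear map $\Psi'$ with $\|\Psi'-\Psi\|\le\delta_1$ satisfies $\|\Psi'^L\|\le1/2$, and so $\sum_{\ell\ge0}|\tr\Psi'^\ell(I)|\le C_2$.

The sum in the lemma equals $\sum_{\ell\ge0}\tr\Psi_\phi^\ell(I)$, where
\[
\Psi_\phi(Y)=\frac1N\sum_{\text{links }(a,b)}\phi K_{ab}YK_{ab}^*\phi .
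\]
So it suffices to show that $\|\Psi_\phi-\Psi\|\le\delta_1$. We first treat $\phi=J$, dividing the links into three groups.
\begin{itemize}
\item \emph{Links at one vertex of a full block.} Here $K_{ab}=K_k$. For $2\le k\le\Delta$, all but $O(1)$ vertices of degree $k$ lie in full blocks. By (D3), the total weight of their links tends to $\pi_kk(k-1)/d=d\pi_{k-2}$. So this group converges to a map within $d\Pr(\mathsf k>\Delta-2)$ of $\Psi$.
\item \emph{Links in special blocks.} Their total weight is at most $\frac1N\sum_{v:k_v>\Delta}(\kappa k_v)^2+O(1/n)$. By (D2), this is small when $\Delta$ and $n$ are large.
\item \emph{Links between two vertices of a full block.} These two vertices sample the list without replacement. Mean-zero functions $F,F'$ of their two tuples of types therefore have covariance $-\Eb_{\mu_k}[FF']/(\Lambda-1)$. Thus $\|K_{ab}\|\le1/(\Lambda-1)$, and this group has norm at most $\Lambda\Delta/(\Lambda-1)^2$.
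\end{itemize}
Choosing first $\Delta$, then $\Lambda$, and then $n$ large, we obtain $\|\Psi_J-\Psi\|\le\delta_1/2$.

Finally, $\Psi_\phi(Y)=\phi J\,\Psi_J(Y)\,J\phi$. Hence $\|\Psi_\phi-\Psi_J\|\le(2\delta+\delta^2)\|\Psi_J\|$, which is at most $\delta_1/2$ for small $\delta$. \qed

\subsection{Proof of Lemma~\ref{lem-harmonic}}\label{app-harmonic}

\emph{Existence.} Fix $S'\in\Sc_{j-1}$ and $a\notin V(S')$. Consider the array that equals one on the matchings $S'\cup\{ab\}$, as $b$ varies, and zero elsewhere. By definition, such arrays span the orthogonal complement of the harmonic arrays. The function associated with such an array is $\sum_bX_{S'\cup\{ab\}}=X_{S'}$, which has degree at most $j-1$. The representation follows by induction on the degree.

\smallskip\noindent\emph{An inclusion--exclusion identity.} Let $\mathbf c\in\mathbb R^{\Sc_j}$ be harmonic, and fix $S_0\in\Sc_{j-i}$ with $0\le i\le j$. In this paragraph, all sets of half-edges are disjoint from $V(S_0)$. For a set $U$ of size $2i$, define
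\[
H_{S_0}(U)=\sum_{S_1:\,V(S_1)=U}c_{S_0\cup S_1}.
\]
If $|Z|=2i-1$, then $\sum_{b\notin Z}H_{S_0}(Z\cup\{b\})=0$. To see this, group the matchings $S_1$ by the partner $a\in Z$ of $b$ and by the matching of $Z\setminus\{a\}$. Each group sums to zero by harmonicity.

Summing over supersets, we get $\sum_{U\supset Z}H_{S_0}(U)=0$ whenever $|Z|<2i$. Inclusion--exclusion now gives
\begin{equation}\label{eq-incl-excl}
\sum_{U\cap Z=\emptyset}H_{S_0}(U)=\sum_{Z'\subset Z}(-1)^{|Z'|}\sum_{U\supset Z'}H_{S_0}(U)=
\begin{cases}0,&|Z|<2i,\\H_{S_0}(Z),&|Z|=2i.\end{cases}
\end{equation}
The sign in the second case is positive because $2i$ is even.

\smallskip\noindent\emph{The norm.} Under $\mathsf U$, a given partial matching with $l$ edges is present with probability
\[
p_l=\prod_{l'=0}^{l-1}\frac1{N-2l'-1}\ge N^{-l}.
\]
Let $|S|\le j$. A partial matching $S'\in\Sc_j$ is compatible with $S$ exactly when its edges outside $S_0=S\cap S'$ avoid $V(S)$. Therefore
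\[
\Eb_{\mathsf U}[X_Sf_{\mathbf c}]=\sum_{S_0\subset S}p_{|S|+j-|S_0|}\sum_{U\cap V(S\setminus S_0)=\emptyset}H_{S_0}(U).
\]
If $|S|<j$, this vanishes by \eqref{eq-incl-excl}. So the functions $f_{\mathbf c^{(j)}}$ are mutually orthogonal. If $|S|=j$, the inner sum equals $H_{S_0}(V(S\setminus S_0))$. Multiplying by $c_S$ and summing over $S\in\Sc_j$, we obtain
\[
\Eb_{\mathsf U}[f_{\mathbf c}^2]=\sum_{|S_0|\le j}p_{2j-|S_0|}\sum_UH_{S_0}(U)^2 .
\]
All terms are nonnegative, and those with $|S_0|=j$ add up to $p_j\|\mathbf c\|^2\ge N^{-j}\|\mathbf c\|^2$. Summing over $j\le D$ proves the lemma. \qed

\end{document}
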